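\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title{Hecke transforms and rank two bundles on projective four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Horrocks--Mumford bundle is shown to be the first term of an infinite sequence. For every $n\ge 4$ there is a stable bundle of rank two on complex projective four-space with $c_1=-1$ and $c_2=n(n-3)$; the first new case is $c_2=10$. The bundles are explicit Hecke transforms of a split bundle along $n$ double hyperplanes. Infinitely many of them are not deformations of pull-backs of any bundle, and the dimensions of their moduli spaces grow at least like $c_2^2/24$.
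\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Atiyah's correspondence \cite{A} turns holomorphic maps from a variety $V$ into the Grassmannian $LG/LG_+$ of a loop group into $G$-bundles on $V\times\PP^1$. Hurtubise and Murray \cite{HuM} extended it to all the flag manifolds of the loop group and studied the Hecke transforms which it brings with it. They showed that, on a rational ruled surface, holomorphic bundles of large degree are plentiful enough to reproduce the topology of the continuous ones through a range of dimensions. In higher dimension the comparison between holomorphic and continuous bundles is much harder, and already its first question, that of existence, is largely open.

The classical test case is rank two on $\PP^4$; see \cite{Ha,OSS}. Horrocks and Mumford \cite{HoM} found a stable bundle there in 1973, with $c_1=-1$ and $c_2=4$. Up to projective transformations it is the only stable bundle with these classes \cite{DS1,D}. As far as we know, every indecomposable rank two bundle on complex $\PP^4$ in the published literature comes from it by twisting and by pulling back along finite maps (cf.\ \cite{DS2}). Other examples are known in positive characteristic \cite{T,MK,MKPR}. Here we use Hecke transforms to prove the following.

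\begin{theorem}\label{main}
For every $n\ge4$ there is a stable holomorphic bundle of rank two on $\PP^4$ with
$$c_1=-1,\qquad c_2=n(n-3).$$
\end{theorem}

The values of $c_2$ are $4,10,18,28,40,\dots$. For comparison, when $c_1=-1$ Schwarzenberger's condition $12\mid c_2(c_2+2)$ allows the positive values $4,6,10,12,\dots$.

The bundles can be written down at once. Choose linear forms $x_1,\dots,x_n$ on $\PP^4$, any four of which are independent. Choose distinct numbers $p_1,\dots,p_n$, and a form $s$ of degree $n-3$ which is non-zero at every point where four of the $x_i$ vanish. Set
\begin{equation}\label{slopes}
Y_i=\sum_{j\ne i}\frac{p_i-p_j}{x_j}
+x_i\Bigg(p_i\Big(\sum_{j\ne i}\frac1{x_j}\Big)^2-\sum_{j\ne i}\frac{p_j}{x_j^2}+\frac{s}{\prod_{j\ne i}x_j}\Bigg).
\end{equation}
This is homogeneous of degree $-1$, so that we can define
\begin{equation}\label{bundle}
E=\{(f,g)\in\cO\oplus\cO(-1)\mid \operatorname{ord}_{x_i=0}(g-Y_if)\ge2\ \text{ for all } i\}.
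\end{equation}
The bundle of Theorem \ref{main} is $E(n)$.

The idea of building reflexive sheaves from configurations of hyperplanes is due to Sasakura \cite{Sa}, who obtained the Horrocks--Mumford bundle in this way; it was developed in \cite{SEK,ADS}, and for toric varieties in \cite{AHW}. The difficulty in all such constructions is local freeness where three or more hyperplanes meet. The new point here is to double the hyperplanes and to treat $s$ as a coordinate on a rational curve in the loop Grassmannian. At $s=\infty$ the Hecke transform is just multiplication by a function, and local freeness spreads out from there. A link between loop Grassmannians and degenerations of rank two bundles on projective space was pointed out by S.~Kumar \cite{K}, in connection with a problem of Koll\'ar and Peskine.

Section 2 sets up the Hecke transforms, and Section 3 proves local freeness. Section 4 computes Chern classes and proves stability. Section 5 shows that the bundles cannot be obtained from any finite list by pull-back and deformation, and that they have many moduli. We work over $\CC$; the only property of the characteristic that is used is $2\neq0$.

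\section{Lattices and Hecke transforms}

Let $V$ be a smooth variety, and let $D_1,\dots,D_n$ be distinct prime divisors. Write $\cO_{D_i}$ for the local ring of $V$ at the generic point of $D_i$. Suppose that for each $i$ we are given a lattice, that is, a rank two submodule $\Lambda_i\subset\cO_{D_i}^2$. After completion this is a point of $LG/LG_+$, for $G=GL(2)$, over the function field of $D_i$. The corresponding \emph{Hecke transform} of $\cO^2$ is the subsheaf of sections whose germ along each $D_i$ lies in $\Lambda_i$. It is coherent and reflexive. We will often use the fact that two reflexive subsheaves of $\cO^2$ which agree in codimension one are equal.

Our lattices will all be of one kind. If $x$ is a local equation of $D$ and $Y\in\cO_D$, the lattice of \emph{slope} $Y$ is
$$\{(f,g)\in\cO_D^2\mid g\equiv Yf \bmod x^2\}.$$

\subsection{A rational curve of lattices}
Let $\varepsilon$ be a non-zero function on $V$, and let $a,b$ be sections of $\cO^2$ such that $a\wedge b$ is $\varepsilon$ times a unit. For $\sigma=\beta/\alpha\in\PP^1$, consider the subsheaf
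\begin{equation}\label{curve}
\langle\, \alpha a+\beta b,\ \varepsilon a,\ \varepsilon b\,\rangle\subset\cO^2 .
\end{equation}
This is locally free on $V\times\PP^1$. Indeed, it has the basis $a+\sigma b,\ \varepsilon b$ where $\sigma\ne\infty$, and the basis $\sigma^{-1}a+b,\ \varepsilon a$ where $\sigma\ne0$.

For example, take $\varepsilon=x$, $a=(1,Y)$ and $b=(0,\eta x)$, with $Y$ regular and $\eta$ a unit. For finite $\sigma$ one gets the lattice of slope $Y+\sigma\eta x$, and for $\sigma=\infty$ one gets $x\cO^2$. In loop group terms, this is the closure of an orbit of an affine root subgroup.

\subsection{An extension lemma}
We will need a local form of the argument behind Horrocks' splitting criterion \cite{Ho}.

\begin{lemma}\label{extension}
Let $T$ be smooth and $r\ge3$. Let $\cF$ be a reflexive sheaf on $\CC^r\times T$ which is locally free on $(\CC^r\setminus0)\times T$. If its restriction to $(\CC^r\setminus0)\times\{t\}$ is trivial, then $\cF$ is locally free at $(0,t)$.
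\end{lemma}

\begin{proof}
Let $R$ be the local ring at $(0,t)$, and let $U\subset\operatorname{Spec}R$ be the complement of $0\times T$. As $\cF$ is reflexive, it suffices to show that a bundle $F$ on $U$ which is trivial on the fibre over $t$ is trivial. We use induction on $\dim T$, the case of a point being the hypothesis.

Let $\tau$ be one of a system of local coordinates on $T$ centred at $t$, and let $U'=U\cap\{\tau=0\}$. By induction $F|_{U'}$ is trivial. Since $r\ge 3$, we have $H^1(U,\cO)=H^1(U',\cO)=0$. Thus $H^1(U',F|_{U'})=0$, and multiplication by $\tau$ is surjective on $H^1(U,F)$.

This $R$-module is finitely generated. To see this, dualise a set of generating sections of $F^*$ to get a sequence of bundles $0\to F\to\cO^N\to Q\to0$ on $U$. Then $H^1(U,F)$ is a quotient of $H^0(U,Q)$, which is finitely generated because the complement of $U$ has codimension at least two. Nakayama's lemma now gives $H^1(U,F)=0$.

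A frame of $F|_{U'}$ therefore lifts to sections of $F$. The line bundle $\det F$ is trivial, as $R$ is factorial, so the determinant of these sections is an element of $H^0(U,\cO)=R$. It is a unit modulo $\tau$, and hence a unit.
\end{proof}

\section{Hecke transforms along a normal crossing}

Fix distinct numbers $p_1,\dots,p_n$, and put $d_{ij}=p_i-p_j$. In this section $x_1,\dots,x_n$ are independent variables, and $u_j=1/x_j$. Define
\begin{align*}
y_i&=\sum_{j\ne i}d_{ij}u_j,\\
z_i&=p_i\Big(\sum_{j\ne i}u_j\Big)^2-\sum_{j\ne i}p_ju_j^2
=\sum_{j\ne i}d_{ij}u_j^2+2p_i\sum_{\substack{j<k\\ j,k\ne i}}u_ju_k .
\end{align*}

It is convenient to allow some of the $u_k$ to vanish, which amounts to deleting hyperplanes. For $I\subset\{1,\dots,n\}$, let $V_I=\CC^n\times\PP^1$, with coordinates
$$x_i\ \ (i\in I),\qquad u_k\ \ (k\notin I),\qquad \sigma\in\PP^1,$$
and put $\varepsilon_I=\prod_{i\in I}x_i$. Let $\cF_I$ be the Hecke transform of $\cO^2$ on $V_I$ which has along $x_i=0$, for each $i\in I$, the slope
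\begin{equation}\label{universal}
Y_i(\sigma)=y_i+x_i\Big(z_i+\sigma\prod_{j\in I,\ j\ne i}u_j\Big).
\end{equation}
For $I=\{1,\dots,n\}$ and $\sigma=s$ this is \eqref{slopes}. Three properties of these sheaves will be used.

\begin{enumerate}
\item[(a)] \emph{Compatibility.} Let $J\subset I$. The open set of $V_I$ where $x_j\ne0$ for all $j\in I\setminus J$ is identified with the open set of $V_J$ where these $u_j$ are non-zero, by setting $\sigma_J=\sigma_I\prod_{j\in I\setminus J}u_j$. This identifies $\cF_I$ with $\cF_J$, and preserves the loci $\sigma=0$ and $\sigma=\infty$.

\item[(b)] \emph{Homogeneity.} Under the action
$$\lambda\cdot(x,u,\sigma)=(\lambda x,\ \lambda^{-1}u,\ \lambda^{|I|-3}\sigma)$$
of $\CC^*$ on $V_I$, each $Y_i(\sigma)$ has weight $-1$. So $\cF_I$ is equivariant, and the set where it is not locally free is closed and invariant.

\item[(c)] \emph{Restriction.} Let $h:T\to V_I$ map a smooth variety into the locus where $\cF_I$ is locally free. Suppose that the functions $x_i\circ h$, $i\in I$, define reduced divisors with no common components. If $\sigma\circ h$ is a regular function, then $h^*\cF_I$ is the Hecke transform with slopes $Y_i\circ h$. If $\sigma\circ h\equiv\infty$, then $h^*\cF_I=\varepsilon_I\cO^2$.
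\end{enumerate}

The first two are immediate from \eqref{universal}. For the third, note that where only one $x_i$ vanishes, $\cF_I$ is the example following \eqref{curve}; in particular it is locally free there. This gives (c) outside a set of codimension two in $T$, and so everywhere.

\begin{theorem}\label{free}
The sheaf $\cF_I$ is locally free at every point where at most three of the $x_i$ vanish, and at every point where $\sigma\ne0$.
\end{theorem}

By (a) and induction on $|I|$, we need only consider points at which all the $x_i$, $i\in I$, vanish. The cases $|I|\le1$ have just been dealt with. We take the others in turn.

\bigskip
\noindent{\it i) Two hyperplanes.} Let $I=\{1,2\}$, and work near a point with $x_1=x_2=0$. Put
$$d=d_{12},\qquad P=\sum_{k\notin I}u_k,\qquad Q=\sum_{k\notin I}p_ku_k .$$
Then, for a regular function $r_1$,
$$Y_1(\sigma)=\frac{A_1}{x_2}+x_1\,\frac{B_1+\sigma x_2}{x_2^2},$$
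where
$$A_1=d+(p_1P-Q)x_2,\qquad B_1=d+2p_1Px_2+r_1x_2^2 .$$
The function $A_1$ is a unit. In the local ring of the divisor $x_1=0$ we get
$$\frac1{Y_1(\sigma)}\equiv w_1-\frac{\sigma x_1x_2}{A_1^2}\ \bmod x_1^2,\qquad\text{where }\ w_1=\frac{x_2}{A_1}-\frac{x_1B_1}{A_1^2}.$$
Now $w_1$ is regular at our point, and expanding gives
\begin{equation}\label{match}
w_1\equiv\frac{x_2-x_1}{d}-\frac{2Q\,x_1x_2}{d^2}\ \bmod (x_1^2,x_2^2).
\end{equation}

Exchanging the indices $1$ and $2$ replaces $d$ by $-d$, and gives $A_2=-d+(p_2P-Q)x_1$ and a function $w_2$. The right hand side of \eqref{match} is unchanged; the $z_i$ were chosen for this purpose. There is therefore a regular function $w$ with $w\equiv w_i\bmod x_i^2$ for $i=1,2$. The unit $\eta=d^2/(A_1A_2)^2$ satisfies $\eta\equiv A_i^{-2}\bmod x_i$, and so
$$\frac1{Y_i(\sigma)}\equiv w-\sigma\eta\, x_1x_2\ \bmod x_i^2,\qquad i=1,2.$$
For finite $\sigma$, the two conditions defining $\cF_I$ thus merge into the single congruence
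\begin{equation}\label{merged}
f\equiv(w-\sigma\eta\, x_1x_2)\,g\ \bmod (x_1x_2)^2 .
\end{equation}
It follows that $\cF_I$ agrees in codimension one with the sheaf \eqref{curve} for
$$\varepsilon=x_1x_2,\qquad a=(w,1),\qquad b=(-\eta\, x_1x_2,\,0).$$
So it equals that sheaf, and is locally free for all $\sigma\in\PP^1$.

\bigskip
\noindent{\it ii) Three hyperplanes.} Let $I=\{1,2,3\}$. By what precedes, $\cF_I$ is locally free away from $x_1=x_2=x_3=0$. Restrict it to the locus where $u_k=0$ for all $k\notin I$. Since $\sigma$ has weight zero in (b), the restriction descends to a vector bundle on $\PP^2\times\PP^1$. By (c), this is a family of bundles
$$F_\sigma\subset\cO\oplus\cO(-1)$$
on $\PP^2$, with $F_\infty\cong\cO(-3)\oplus\cO(-4)$. For every $\sigma$, the bundle $F_\sigma(3)$ then has
$$c_1=-1,\qquad c_2=0,\qquad \chi=1 .$$

\begin{lemma}\label{triangle}
For all $\sigma$, one has $F_\sigma\cong\cO(-3)\oplus\cO(-4)$.
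\end{lemma}

\begin{proof}
Let $\sigma$ be finite. We first show that $H^0(F_\sigma(2))=0$. A section consists of a quadratic form $f$ and a linear form $g$. For $\{i,j,k\}=\{1,2,3\}$, the equation $g=y_if$ on the line $x_i=0$ reads
$$x_jx_k\,g=(d_{ij}x_k+d_{ik}x_j)f .$$
So on this line $f=\gamma_ix_jx_k$ and $g=\gamma_i(d_{ij}x_k+d_{ik}x_j)$, for some constant $\gamma_i$. The coefficient of $x_k$ in $g$ is then both $\gamma_id_{ij}$ and $\gamma_jd_{ji}$, so that
$$\gamma_1=-\gamma_2=\gamma_3=-\gamma_1 .$$
Hence all the $\gamma_i$ are zero. The forms $f$ and $g$ vanish on three lines, and are zero.

By Serre duality, $h^2(F_\sigma(3))=h^0(F_\sigma(1))=0$. As $\chi=1$, the bundle $F_\sigma(3)$ has a non-zero section. It vanishes on no curve, because $H^0(F_\sigma(2))=0$, and then it vanishes nowhere, because $c_2=0$. Thus $F_\sigma(3)$ is an extension of $\cO(-1)$ by $\cO$, and splits.
\end{proof}

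By Lemma \ref{extension}, $\cF_I$ is locally free at each point $(0,0,\sigma)$. This point is the limit of $\lambda\cdot(0,u,\sigma)$ as $\lambda\to\infty$. By (b), $\cF_I$ is locally free at $(0,u,\sigma)$ as well.

\bigskip
\noindent{\it iii) Four or more hyperplanes.} Let $|I|\ge4$, and work on the open set $\sigma\ne0$. By (a) and induction, $\cF_I$ is locally free there, except possibly where all the $x_i$ vanish. By (c), its restriction to $(\CC^I\setminus0)\times\{u=0,\ \sigma=\infty\}$ is the trivial bundle $\varepsilon_I\cO^2$. Lemma \ref{extension} shows that $\cF_I$ is locally free at $(0,0,\infty)$.

This time $\sigma$ has positive weight. If $\sigma\ne0$, then $\lambda\cdot(0,u,\sigma)$ tends to $(0,0,\infty)$ as $\lambda\to\infty$. By (b), $\cF_I$ is locally free at $(0,u,\sigma)$. This completes the proof of Theorem \ref{free}.\qed

\section{Bundles on projective four-space}

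Now let $n\ge4$, and let $x_i$, $p_i$ and $s$ be as in the introduction. Only finitely many points lie on four of the hyperplanes $H_i=\{x_i=0\}$, so a general $s$ will do. We write
$$\varepsilon=\prod_jx_j,\qquad m_i=\prod_{j\ne i}x_j,\qquad \ell_i=m_iy_i=\sum_{j\ne i}d_{ij}\prod_{k\ne i,j}x_k .$$
On $H_i\cap H_j$ only one term of $\ell_i$ survives. Hence the common zeroes of $\ell_i$ and $m_i$ on $H_i$ are exactly the lines $H_i\cap H_j\cap H_k$. We call these the \emph{triple lines} of $H_i$.

\begin{proposition}\label{chern}
The sheaf $E$ of \eqref{bundle} is locally free, and $E(n)$ has $c_1=-1$ and $c_2=n(n-3)$.
\end{proposition}

\begin{proof}
Let $I=\{1,\dots,n\}$. By the choice of $s$ and Theorem \ref{free}, the map
$$(x_1,\dots,x_n,s):\CC^5\setminus0\longrightarrow V_I$$
takes values in the locus where $\cF_I$ is locally free. By (c), the pull-back of $\cF_I$ is the lift of $E$ to $\CC^5\setminus0$. So $E$ is locally free.

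To find the Chern classes, restrict to a plane $\Pi$ which meets no triple line. It cuts the $H_i$ in $n$ lines $C_i$, forming a nodal curve $C$. By the local descriptions of Section 3, in particular \eqref{merged}, there is an exact sequence
$$0\to E|_\Pi\to\cO\oplus\cO(-1)\to L\to0,$$
in which $L$ is a line bundle on the double curve $2C$. On $C_i$ the quotient map is $(f,g)\mapsto m_ig-\ell_if$. As $\ell_i$ and $m_i$ have no common zero on $C_i$, we get $L|_{C_i}\cong\cO_{C_i}(n-2)$. By Riemann--Roch, $L$ has the same Hilbert polynomial as $\cO_{2C}(n-2)$, and so the same Chern classes. If $h$ is the class of a line in $\Pi$, then
$$c(E(n)|_\Pi)=\frac{(1+nh)(1+(n-1)h)(1-2h)}{1+(2n-2)h}=1-h+n(n-3)h^2 .$$
\end{proof}

For stability, the first order part of the conditions \eqref{bundle} does most of the work. Let $W_k$ be the space of pairs of forms $(f,g)$, of degrees $k$ and $k-1$, with $m_ig=\ell_if$ on $H_i$ for all $i$. It contains $H^0(E(k))$.

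\begin{lemma}\label{sections}
Let $(f,g)\in W_k$. On each $H_i$ there is a unique form $\gamma_i$, of degree $k-n+1$, with
$$f|_{H_i}=\gamma_im_i,\qquad g|_{H_i}=\gamma_i\ell_i .$$
It vanishes on all the triple lines of $H_i$.
\end{lemma}

\begin{proof}
The forms $\ell_i$ and $m_i$ are coprime on $H_i$, which gives $\gamma_i$. On the plane $H_i\cap H_j$ one has $\ell_i=-\ell_j$, and this form is not identically zero. Comparing the two expressions for $g$ gives $\gamma_i=-\gamma_j$ on that plane. On a triple line three such equations hold, and they force $\gamma_i=-\gamma_i$.
\end{proof}

\begin{proposition}\label{stable}
The bundle $E$ is stable.
\end{proposition}

\begin{proof}
Since $c_1(E(n))=-1$, we must show that $H^0(E(n))=0$. Let $(f,g)$ be a section. The forms $\gamma_i$ of Lemma \ref{sections} are linear. Three of the other hyperplanes cut out three triple lines in $H_i$, and these span $H_i$, because any four of the $x_j$ are independent. So every $\gamma_i$ is zero, and $\varepsilon$ divides $f$ and $g$.

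As $f$ and $g$ have degrees $n$ and $n-1$, we have $g=0$ and $f=c\,\varepsilon$ for a constant $c$. But $Y_i$ is a unit at the generic point of $H_i$, so that $Y_i\varepsilon$ vanishes there only to first order. Thus $c=0$.
\end{proof}

Propositions \ref{chern} and \ref{stable} prove Theorem \ref{main}.

\subsection{Two examples}
For $n=4$, the condition on $s$ says that $x_1,\dots,x_4,s$ are homogeneous coordinates. The bundle $E(4)$ is stable with $c_1=-1$ and $c_2=4$, and so by \cite{DS1,D} it is the Horrocks--Mumford bundle.

For $n=5$, one can take $x_1,\dots,x_5$ to be the homogeneous coordinates, with $p_i=i$ and $s=x_1^2+\dots+x_5^2$. Then $E(5)$ is a stable bundle, defined over $\QQ$, with $c_1=-1$ and $c_2=10$.

\section{Pull-backs and moduli}

\noindent{\it i) Pull-backs.} The discriminant $\Delta=c_1^2-4c_2$ of a rank two bundle is unchanged by twisting and by deformation. It is multiplied by $d^2$ under pull-back by a map $\PP^4\to\PP^4$ given by forms of degree $d$. For our bundles it is
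$$\Delta_n=10-(2n-3)^2=-15,\ -39,\ -71,\ -111,\ -159,\ \dots$$
In particular, the bundle with $c_2=10$ cannot be derived from the Horrocks--Mumford bundle by these operations.

\begin{proposition}
For a set of $n$ of lower density greater than $1/2$, the bundle $E$ is not a deformation of a twist of the pull-back of any bundle by a map with $d>1$. No finite set of bundles gives all the stable rank two bundles on $\PP^4$ by twisting, pull-back and deformation.
\end{proposition}

\begin{proof}
The $\Delta_n$ are distinct, so both statements follow if $\Delta_n$ is square-free for a set of $n$ of lower density greater than $1/2$. The number $\Delta_n$ is odd, and is never divisible by $25$. For any other odd prime $q$, the condition $q^2\mid\Delta_n$ confines $n$ to at most two classes modulo $q^2$, and it forces $q<2n$. The number of $n\le N$ with $\Delta_n$ not square-free is then at most
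$$\sum_{\substack{q\ \mathrm{prime}\\ 3\le q<2N}}\Big(\frac{2N}{q^2}+2\Big)\ \le\ 2\Big(\frac{\pi^2}8-1\Big)N+o(N),$$
and $2(\pi^2/8-1)<1/2$.
\end{proof}

\bigskip
\noindent{\it ii) Moduli.} The Horrocks--Mumford bundle is rigid up to projective transformations. For large $n$, our bundles are far from rigid.

\begin{proposition}
The moduli space of stable rank two bundles on $\PP^4$ with $c_1=-1$ and $c_2=n(n-3)$ has dimension at least
$$\binom{n+1}{4}-70n^2 .$$
\end{proposition}

\begin{proof}
Fix the $x_i$ and $p_i$, and let $s$ vary. The admissible $s$ form an open set in a vector space of dimension $\binom{n+1}4$. The bundles $E_s$ are pulled back from $\cF_I$, so they form an algebraic family and define a map to the moduli space. We bound the dimension of its fibres.

The subsheaf $E_s\subset\cO\oplus\cO(-1)$ determines $s$ on each $H_i$, and hence determines $s$, as $\deg s<n$. Since $E^*\cong E(2n+1)$, the set of $s$ with $E_s\cong E$ has dimension at most
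$$\dim\operatorname{Hom}(E,\cO\oplus\cO(-1))=h^0(E(2n+1))+h^0(E(2n)).$$
It remains to see that $h^0(E(k))\le35n^2$ for $k\le2n+1$.

The ideal of the triple lines of $H_i\cong\PP^3$ is generated by the $n-1$ products $m_i/x_j$, of degree $n-2$. Indeed, a form in this ideal is divisible by $m_i/x_j$ on the plane $x_j=0$; one subtracts a multiple of $m_i/x_j$, divides by $x_j$, and uses induction on the number of planes. The forms $\gamma_i$ of Lemma \ref{sections} have degree at most $n+2$, and so each lies in a space of dimension at most $(n-1)\,h^0(\PP^3,\cO(4))=35(n-1)$.

The sections of $E(k)$ with all $\gamma_i=0$ form the space $\varepsilon W_{k-n}$. Apply Lemma \ref{sections} to $W_{k-n}$. Its forms $\gamma_i$ have degree at most two, and its elements with all $\gamma_i=0$ are $\varepsilon$ times a pair of forms of degrees at most one and zero. So $\dim W_{k-n}\le10n+6$, and
$$h^0(E(k))\le35n(n-1)+10n+6\le35n^2 .$$
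\end{proof}

\bigskip
\noindent{\it iii) What is not proved.} Theorem \ref{main} reaches a sparse set of the Chern classes allowed by topology, and does not settle which of the others occur. Nor does the method give a bundle on $\PP^5$. On $\PP^N$, for general $x_i$ and $s$, formula \eqref{bundle} defines a reflexive sheaf which by Theorem \ref{free} is locally free outside the set where $s$ and four of the $x_i$ vanish. This set has codimension five, and is non-empty as soon as $N\ge5$. The exception in Theorem \ref{free} cannot simply be dropped: if $\cF_I$ were free at the origin for $|I|=n=4$, the Horrocks--Mumford bundle would split.

\begin{thebibliography}{MKPR}

\bibitem[ADS]{ADS} H. Abo, W. Decker and N. Sasakura, {\em An elliptic conic bundle in $\PP^4$ arising from a stable rank-3 vector bundle}, Math. Z. 229 (1998), 725--741.

\bibitem[AHW]{AHW} K. Altmann, A. Hochenegger and F. Witt, {\em Horrocks--Mumford sheaves on toric varieties}, arXiv:2611.19407.

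\bibitem[A]{A} M.F. Atiyah, {\em Instantons in two and four dimensions}, Comm. Math. Phys. 93 (1984), 437--451.

\bibitem[D]{D} W. Decker, {\em Stable rank 2 vector bundles with Chern-classes $c_1=-1$, $c_2=4$}, Math. Ann. 275 (1986), 481--500.

\bibitem[DS1]{DS1} W. Decker and F.-O. Schreyer, {\em On the uniqueness of the Horrocks--Mumford bundle}, Math. Ann. 273 (1986), 415--443.

\bibitem[DS2]{DS2} W. Decker and F.-O. Schreyer, {\em Pullbacks of the Horrocks--Mumford bundle}, J. Reine Angew. Math. 409 (1990), 215--220.

\bibitem[Ha]{Ha} R. Hartshorne, {\em Algebraic vector bundles on projective spaces: a problem list}, Topology 18 (1979), 117--128.

\bibitem[Ho]{Ho} G. Horrocks, {\em Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. (3) 14 (1964), 689--713.

\bibitem[HoM]{HoM} G. Horrocks and D. Mumford, {\em A rank 2 vector bundle on $\PP^4$ with 15,000 symmetries}, Topology 12 (1973), 63--81.

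\bibitem[HuM]{HuM} J. Hurtubise and M. Murray, {\em Loop groups and holomorphic bundles}, arXiv:0812.3684.

\bibitem[K]{K} S. Kumar, {\em An approach towards the Koll\'ar--Peskine problem via the instanton moduli space}, arXiv:1202.1267.

\bibitem[MK]{MK} N. Mohan Kumar, {\em Construction of rank two vector bundles on $\PP^4$ in positive characteristic}, Invent. Math. 130 (1997), 277--286.

\bibitem[MKPR]{MKPR} N. Mohan Kumar, C. Peterson and A.P. Rao, {\em Construction of low rank vector bundles on $\PP^4$ and $\PP^5$}, J. Algebraic Geom. 11 (2002), 203--217.

\bibitem[OSS]{OSS} C. Okonek, M. Schneider and H. Spindler, {\em Vector Bundles on Complex Projective Spaces}, Progress in Mathematics 3, Birkh\"auser, 1980.

\bibitem[Sa]{Sa} N. Sasakura, {\em Configuration of divisors and reflexive sheaves}, Proc. Japan Acad. Ser. A 65 (1989), 27--30.

\bibitem[SEK]{SEK} N. Sasakura, Y. Enta and M. Kagesawa, {\em Construction of rank two reflexive sheaves with similar properties to the Horrocks--Mumford bundle}, Proc. Japan Acad. Ser. A 69 (1993), 144--148.

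\bibitem[T]{T} H. Tango, {\em On morphisms from projective space $\PP^n$ to the Grassmann variety $Gr(n,d)$}, J. Math. Kyoto Univ. 16 (1976), 201--207.

\end{thebibliography}
\end{document}
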